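\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\numberwithin{equation}{section}

\def\C{\mathbb C}\def\Z{\mathbb Z}
\def\g{\bar{\mathfrak g}}\def\h{\bar{\mathfrak h}}\def\a{\mathfrak a}
\def\W{\bar W}\def\Fl{\mathcal F\ell}
\def\V{\mathbb V}\def\bV{\mathbf V}\def\CB{\mathcal C}
\def\L{\mathcal L}\def\B{\mathsf B}\def\R{\mathsf R}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Res}{Res}

\title[Logarithmic modularity and affine Springer fibres]{Logarithmic modularity and affine Springer fibres at non-admissible levels}
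\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L_k$ be a simply-laced simple affine vertex algebra at a non-admissible level $k=-h+m/u$, where $m$ is an elliptic regular number. For $m>h/2$ we prove the mirror symmetry, proposed by Shan, Xie and Yan, between $L_k$ and an affine Springer fibre of slope $u/m$. The genus one conformal blocks of $L_k$, including the logarithmic ones, are identified with the equivariant $K$-theory of the fibre at a root of unity, compatibly with the double affine Weyl group and with $SL(2,\Z)$. The scheme of highest weights of $L_k$ is the spectrum of the cohomology of the fixed locus. The torus fixed quotient of Zhu's $C_2$-algebra is a simple module over a rational Cherednik algebra. For $m\le h/2$ we show that the proposed correspondence fails.
\end{abstract}
\maketitle

\section*{Introduction}

In \cite{SXY1}, Shan, Xie and Yan proposed a mirror symmetry between the vertex algebra of a four-dimensional $\mathcal N=2$ superconformal theory and its Coulomb branch. Let $\g$ be a simply-laced simple Lie algebra of rank $\ell$ and Coxeter number $h$. Let $L_k$ be its simple affine vertex algebra at a level
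\[k+h=m/u,\qquad m,u\ge1,\quad (m,u)=1,\]
where $m$ is an elliptic regular number of the Weyl group. The mirror of $L_k$ is an affine Springer fibre $\Fl_\gamma$ of slope $u/m$. Simple modules should correspond to components of its $\C^\times$-fixed locus, the modular action should come from a double affine Hecke algebra, and Zhu's $C_2$-algebra should be related to a cohomology ring. The first two predictions were proved in \cite{SXY2} for $m=h$. That level is admissible, so category $\mathcal O$ of $L_k$ is semisimple and the characters span a representation of $SL(2,\Z)$.

For $m<h$ the level is not admissible. The fixed locus has components of positive dimension, and modular transforms of characters involve powers of $\tau$. Xie \cite{X} has formulated and tested the expected correspondence in this setting. We prove it for $m>h/2$, and we show that it fails for all other $m$.

The elliptic regular numbers with $h/2<m<h$ are
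\begin{equation}\tag{$*$}\label{list}
(\g,m)=(D_{2n},2n),\quad(E_6,9),\quad(E_7,14),\quad(E_8,24),\quad(E_8,20).
\end{equation}
The denominator $u$ is arbitrary. For $u=1$ the list includes $L_{2-2n}(D_{2n})$, $L_{-3}(E_6)$, $L_{-4}(E_7)$ and $L_{-6}(E_8)$. Theorems A, B and C concern the cases \eqref{list}.

Let $\Fl$ be the affine flag variety of the simply connected group of $\g$, with Iwahori subgroup $\mathbf I$. Let $a\in\C^\times$ act through $(a^{u\rho},a^m)$, where the second factor rotates the loop. Let $\gamma\in\g(\!(t)\!)$ be a generic vector of weight $u$, and let $\Fl_\gamma\subset\Fl$ be its affine Springer fibre. Let $\B$ be the Cartan subquotient of the Zhu algebra of $L_k$. Its points are the highest weights of $L_k$-modules.

\begin{thmA}[Theorem \ref{main}]
There is an isomorphism of algebras $\B\simeq H^*(\Fl_\gamma^{\C^\times})$. It induces a bijection from $\pi_0(\Fl_\gamma^{\C^\times})$ to the set of simple highest weight $L_k$-modules. The component lying in the same component of $\Fl^{\C^\times}$ as $w\mathbf I$ corresponds to the highest weight $w^{-1}.(k\varpi_0)$.
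\end{thmA}

Our main result concerns modularity. Let $\CB$ be the space of genus one conformal blocks of $L_k$ with Cartan parameter $z$. It consists of all solutions $f(z,\tau)$ of the differential equations imposed on characters by the null vectors, see Section \ref{s:blocks}. Put $\zeta=e^{-2\pi i/u}\in\C^\times$ and $\bV=H^*(\Fl_\gamma^{\zeta})$. By localisation, $\bV$ is the equivariant $K$-theory of $\Fl_\gamma$ specialised at $\zeta$. It contains the classes $[\L_\lambda]$ of line bundles. Let $c$ be the central charge of $L_k$, let $Q$ be the root lattice, and let $S$ be the modular transformation $\tau\mapsto-1/\tau$.

\begin{thmB}[Theorem \ref{main}]
The assignment
\[[\L_{\nu+n\varpi_0}]\longmapsto e^{2\pi inc/24}\,(S\ch L_k)(z+\nu,\tau+n),\qquad \nu\in Q,\ n\in\Z,\]
defines an isomorphism $\bV\simeq\CB$ of modules over the double affine Weyl group. There is a unique projective action of $SL(2,\Z)$ on $\bV$ compatible with the standard automorphisms of this group, and it corresponds to the modular action on $\CB$. The characters of the simple highest weight $L_k$-modules form a basis of the non-logarithmic part of $\CB$, and their modular transforms span $\CB$.
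\end{thmB}

The operators $S$ and $T$ are computed in Theorem \ref{theta}. The number of simple modules and the dimension of $\CB$ are $u^\ell$ times the following numbers.
\[
\begin{array}{c|ccccc}
&(D_{2n},2n)&(E_6,9)&(E_7,14)&(E_8,24)&(E_8,20)\\\hline
\text{simple modules}&\sum_{j<n}\binom{2n}{j}&7&8&9&44\\
\dim\CB&\frac n2\binom{2n}{n}&8&9&10&54
\end{array}
\]

Next, let $\R$ be the quotient of the $C_2$-algebra of $L_k$ by the root vectors. It is the ring of functions on the torus fixed subscheme of the associated scheme.

\begin{thmC}[Theorem \ref{main}]
As a quotient of the ring of polynomials on the Cartan subalgebra, $\R$ is the simple module $\mathfrak L_{u/m}(\mathrm{triv})$ over the rational Cherednik algebra. It is the associated graded ring of $H^*(\Fl_\gamma^{\C^\times})$ for the filtration by polynomial degree.
\end{thmC}

This filtration is the perverse filtration of Oblomkov and Yun \cite{OY}. Finally, the bound on $m$ is sharp.

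\begin{thmD}[Theorem \ref{fail}]
Let $m\le h/2$ be an elliptic regular number. Then $L_k$ has either infinitely many simple highest weight modules, or one whose highest weight is not in the dot orbit of $k\varpi_0$ under the extended affine Weyl group.
\end{thmD}

Some special cases were known. For $u=1$ in types $D_4$, $E_6$, $E_7$ and $(E_8,24)$, the simple modules were classified in \cite{Pe,AM} and their characters were found in \cite{KW,BKK}. The differential equations for $L_{-2}(D_4)$ were studied in \cite{ZPW}. The $405=5\cdot3^4$ simple modules of $L_{-14/3}(D_4)$ were found in \cite{AV}. Arakawa, van Ekeren and Li \cite{AvEL} developed a general theory of such conformal blocks and showed that trace functions span them under a semisimplicity hypothesis. In our cases trace functions do not span. Shan, Yan and Zhao \cite{SYZ} conjecture a description of blocks of $L_k$-modules by Kazhdan--Lusztig cells. We do not treat non-simply-laced types, or $\mathcal W$-algebras of nonzero nilpotent elements.

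The proof compares a lower and an upper bound. In Sections \ref{s:char} and \ref{s:mod} we compute the representation of the Jacobi group generated by the vacuum character, starting from the method of \cite{BKK}. Its dimension bounds those of $\CB$, $\B$, $\R$ and $\bV$ from below. In Section \ref{s:sing} we show that certain singular vectors generate submodules over Cherednik algebras, which gives the upper bound. The link with Dunkl operators appears at boundary admissible levels in work of Arakawa and Yan \cite{AY}; we use an identity of Adamovi\'c, Dai and Sun \cite{ADS}. The two bounds coincide.

\section{The vacuum character}\label{s:char}

\subsection{Notation}
Let $\h$ be a Cartan subalgebra of $\g$, with roots $\bar\Phi$, highest root $\theta$, Weyl vector $\rho$, Weyl group $\W$ and sign character $\epsilon$. We identify $\h$ with $\h^*$ by the form for which roots have square length $2$. The root and weight lattices are $Q\subset P$. The simple roots $\alpha_i$, $i\in\bar I$, are numbered as in Bourbaki, and $I=\bar I\cup\{0\}$. Put $\kappa=k+h=m/u$. Write $L_k=V^k/N$, where $V^k$ is the universal affine vertex algebra.

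For $\lambda\in\h$, let $M(\lambda)$ and $L(\lambda)$ be the Verma and simple modules of level $k$ whose highest weight has finite part $\lambda-\rho$. Thus $L_k=L(\rho)$. The dot action of $W=\W\ltimes t_Q$ becomes $t_\beta\lambda=\lambda+\kappa\beta$. An affine root $\alpha+n\delta$ is viewed as the function $(\alpha,\cdot)+n\kappa$ on $\h$. The simple ones are $a_i=(\alpha_i,\cdot)$ and $a_0=\kappa-(\theta,\cdot)$. The integral Weyl group of $k\varpi_0$ is $W_u=\W\ltimes t_{uQ}$.

The character of a module is $\ch M=\Tr_M e^{2\pi iz}q^{L_0-c/24}$, with $z\in\h$ and $q=e^{2\pi i\tau}$. For highest weight modules it converges on
\[\Omega=\{(z,\tau)\mid -\operatorname{Im}\tau<\operatorname{Im}(\alpha,z)<0\text{ for all }\alpha\in\bar\Phi_+\}.\]
Let $D$ be the normalised Weyl--Kac denominator. Then
\[D\ch M(\lambda)=e_\lambda:=e^{2\pi i(\lambda,z)+\pi i\tau|\lambda|^2/\kappa}.\]

\subsection{Elliptic regular numbers}
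From now on $m<h$ is an elliptic regular number. Put $d=\frac12(|\bar\Phi|/m-\ell)$. For $\mu\in P$, let $d(\mu)$ be the number of positive roots $\alpha$ with $(\mu,\alpha)\in m\Z$.

\begin{lemma}\label{unique}
We have $d(\mu)\ge d$, with equality if and only if $\mu\in\W\rho+mQ$.
\end{lemma}

\begin{proof}
The automorphism $\exp(2\pi i\ad\mu/m)$ has order $m'$ dividing $m$, and its fixed subalgebra has dimension $\ell+2d(\mu)$. By \cite[Theorem 1]{R1} this dimension is at least $|\bar\Phi|/m'$, with equality exactly for elliptic regular automorphisms. The inner ones of order $m$ form a single conjugacy class, that of $\mu=\rho$ \cite{RLYG}. This proves the lemma with $mP$ in place of $mQ$.

In the simply connected group, $g=\exp(2\pi i\rho/m)$ normalises a maximal torus on which it has finitely many fixed points. Every element of this torus is a commutator with $g$. So $g$ is conjugate to its product with any central element, and $\W\rho+mP=\W\rho+mQ$.
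\end{proof}

By \cite[Theorem 1.1]{ADS}, $L_k$ is quasi-lisse exactly for the pairs $(\g,m)$ in the following table. The left half is the list \eqref{list}.
\[
\begin{array}{ccccc|ccccc}
\g&m&e&\Phi_J&F&\g&m&e&\Phi_J&F\\\hline
D_{2n}&2n&[2n+1,2n-1]&(n-1)A_1&1&E_6&6&E_6(a_3)&3A_1&S_2\\
E_6&9&E_6(a_1)&A_1&1&E_7&6&E_7(a_5)&2A_2+A_1&S_3\\
E_7&14&E_7(a_1)&A_1&1&E_8&15&E_8(a_4)&4A_1&S_2\\
E_8&24&E_8(a_1)&A_1&1&E_8&12&E_8(a_5)&A_2+3A_1&S_2\\
E_8&20&E_8(a_2)&2A_1&1&E_8&10&E_8(a_6)&2A_2+2A_1&S_3\\
&&&&&E_8&6&E_8(a_7)&A_4+A_3&S_5
\end{array}
\]
Unless stated otherwise, $(\g,m)$ is in this table. Here $e$ is a distinguished nilpotent element with dominant neutral element $2\xi$, and $J=\{i\in\bar I\mid(\xi,\alpha_i)=0\}$. Let $G$ be the adjoint group, and let $G_J\subset P_J$ be the Levi and parabolic subgroups attached to $J$. The centraliser $Z$ of $e$ in $G$ lies in $P_J$, and $F\subset G_J$ is its reductive part.

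The weighted Dynkin diagrams show that $(\xi,\alpha_i)=1$ for $i\in\bar I\setminus J$, that $(\xi,\theta)=m-1$, and that $|\Phi_J^+|=d$. So $\xi$ lies in the closed fundamental alcove of $W_u$ and has stabiliser $W_J$. By Lemma \ref{unique} we can write $\rho=w(\xi+m\nu_0)$, with $w\in\W$ and $\nu_0\in Q$ strictly $J$-dominant. The roots of height $m$ are simple in $w\Phi_J$. Their number is the number of exponents $\ge m$, which equals $|J|$ in each row. Hence
\begin{equation}\label{nu0}
(\nu_0,\alpha_j)=1\qquad(j\in J).
\end{equation}
Note also that every prime dividing $|P/Q|$ divides $m$.

\subsection{A character formula}
Let $V_\nu$ be the simple $G_J$-module of highest weight $\nu$. The next proposition is our starting point. Its proof follows \cite{BKK}, which treats the subregular orbit. A multiplicity one statement similar to the one in its last step appears in \cite{JSW}.

\begin{prop}\label{char}
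We have
\[D\ch L_k=\pm\sum_{w\in\W}\epsilon(w)\sum_{\nu}\dim (V_{\nu-\nu_0})^F\;e_{w(\xi+m\nu)},\]
where $\nu$ runs over the strictly $J$-dominant elements of $Q$.
\end{prop}

\begin{proof}
Let $C_y=\sum_xP_{x,y}(1)x$ be the Kazhdan--Lusztig basis of $\Z[W_u]$, and let $c_y$ be the dual functionals. For $y$ longest in $yW_J$, the theorem of Kashiwara and Tanisaki \cite{KT} reads
\[D\ch L(y\xi)=\sum_{x\in W_u}c_y(x)\,e_{x\xi}.\]
Such a $y$ is shortest in $\W y$ if and only if $y\xi$ is strictly dominant. In that case $c_y$ factors through the antispherical module $\mathrm{sgn}\otimes_{\W}\Z[W_u]$. We identify this module with $\Z[Q]$ by $1\otimes t_{u\nu}\mapsto e^\nu$. The coefficient of $e_{w(\xi+m\nu)}$ is then $\epsilon(w)c_y(b_\nu)$, where
\[b_\nu=\sum_{w'\in W_J}\epsilon(w')e^{w'\nu}.\]
Each $b_\nu$ is a combination of the images $\bar C_y$ of the $C_y$ with $y$ as above. The numerator of $L(\lambda)$ involves only $e_{\lambda'}$ with $|\lambda'|\ge|\lambda|$, and $\rho$ is the unique shortest strictly dominant weight. Therefore $b_{\nu_0}=\pm\bar C_y$ for the element $y$ with $y\xi=\rho$. It remains to compute the coefficient of $b_{\nu_0}$ in $b_\nu$, expanded in the canonical basis.

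Let $\tilde{\mathcal N}$ be the Springer resolution for $G$, and identify $\Z[Q]$ with $K^G(\tilde{\mathcal N})$ by line bundles. We use the following consequence of \cite{AB}, \cite[Theorem 2]{B} and \cite[\S6.2]{BM}; see also \cite[\S4]{BKK}. Up to sign, the canonical basis consists of the classes of the simple perversely exotic sheaves. Those supported over $\overline{Ge}$ form a basis of the $K$-group with this support. Restriction over the open orbit maps this group to $K^Z(\mathcal B_e)$, where $\mathcal B_e$ is the Springer fibre. It kills the basis elements supported over the boundary. Up to sign, it takes the others bijectively to the classes of the simple $Z$-equivariant modules over a finite-dimensional algebra $\mathcal A_e$. The identification $K^Z(\mathcal B_e)\simeq K^Z(\mathcal A_e)$ used here commutes with forgetting equivariance and with tensoring by representations of $Z$.

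By \eqref{nu0} and the Koszul resolution, $\pm b_{\nu_0}$ is the class of a line bundle $\mathcal O(\lambda_0)$ restricted to $G\times^B\mathfrak u_J\subset\tilde{\mathcal N}$. Here $\mathfrak u_J$ is the nilradical of $\operatorname{Lie}P_J$. By Weyl's formula, $b_\nu$ is obtained from $b_{\nu_0}$ by tensoring with the bundle attached to $V=V_{\nu-\nu_0}$, or to its dual, according to conventions. This subvariety maps onto $\overline{Ge}$, with fibre $P_J/B$ over $e$. So the image $\bar b$ of $b_{\nu_0}$ in $K^Z(\mathcal B_e)$ is, up to sign, a line bundle on $P_J/B$, and the image of $b_\nu$ is $[V]\bar b$.

The functional $\chi(-\otimes\mathcal O(-\lambda_0))$ on $K(\mathcal B_e)$ is integral and $Z$-invariant, and takes the value $\pm1$ on $\bar b$. In particular $\bar b\ne0$, so $\bar b=\pm[E]$ for a simple equivariant module $E$. The composition factors of $E$ over $\mathcal A_e$ are conjugate under $Z$, so the functional is constant on them. Hence $E$ is simple over $\mathcal A_e$. By Schur's lemma, its tensor products with the irreducible representations of $F$ are simple and pairwise non-isomorphic. The coefficient of $\bar b$ in $[V]\bar b$ is therefore $\dim V^F$.
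\end{proof}

\section{Modularity}\label{s:mod}

\subsection{The Jacobi group}
For $\nu\in Q$ and $w\in\W$, consider the operators
\begin{gather*}
X_\nu f=f(z+\nu,\tau),\qquad Y_\nu f=e^{2\pi ik(\nu,z)+\pi ik\tau|\nu|^2}f(z+\tau\nu,\tau),\qquad wf=f(w^{-1}z,\tau),\\
Tf=f(z,\tau+1),\qquad Sf=e^{-\pi ik|z|^2/\tau}f(z/\tau,-1/\tau).
\end{gather*}
The first three families generate an action of the double affine Weyl group. Its group algebra is the double affine Hecke algebra at $t=1$, with $q$ specialised to $e^{-2\pi i\kappa}$. The operators $S$ and $T$ generate an action of $SL(2,\Z)$ which normalises it and induces the standard automorphisms of \cite{Ch}. Put $T_0=e^{2\pi ic/24}T$, so that $T_0$ fixes $\ch L_k$.

Let $\V$ be the smallest space of functions that contains $\ch L_k$ and is stable under these operators. In this section we identify $f$ with its numerator $Df$. On numerators, $k$ is replaced by $\kappa$ and $w$ by $\epsilon(w)w$. The operator $S$ acquires the factor $(-i\tau)^{-\ell/2}$ and a fourth root of unity.

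For $a\in\h$, put $x_a=\frac1{2\pi i}\partial_a$ and $y_a=\tau x_a+\kappa(a,z)$. These generate a Weyl algebra $\mathcal D$. Conjugation acts on the pair $(x_a,y_a)$ as follows:
\begin{equation}\label{conj}
\begin{aligned}
X_\nu&:(x_a,\ y_a+\kappa(a,\nu)),&\qquad Y_\nu&:(x_a-\kappa(a,\nu),\ y_a),\\
T&:(x_a,\ x_a+y_a),& S&:(y_a,\ -x_a).
\end{aligned}
\end{equation}
Let $\Theta$ be the span of the series $\sum_{\lambda\in\mu+nQ}e_\lambda$ with $\mu\in\mathbb Q\otimes Q$ and $n\ge1$. It is stable under all the operators above, and hence so is $\mathcal D\Theta$. Each element of $\mathcal D\Theta$ has a unique expansion $\sum f_\lambda(z,\tau)e_\lambda$ with polynomial coefficients. We call it \emph{non-logarithmic} if all $f_\lambda$ are constant. An element of $\mathcal D\otimes\Theta$ of degree $j$ in $y$ has coefficients of maximal degree $j$ in $z$. It follows that $\mathcal D\otimes\Theta\to\mathcal D\Theta$ is injective, and that the non-logarithmic part is $\C[x]\otimes\Theta$.

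Write $\dim V_{\nu-\nu_0}^F$ as the average over $g\in F$ of the trace of $g$. Extend each trace to a $W_J$-anti-invariant function of $\nu\in Q$. By Weyl's formula, it is a sum of polynomials multiplied by characters $\nu\mapsto e^\nu(g')$, where $g'$ is a torus element conjugate to $g$. So Proposition \ref{char} gives $\V\subset\mathcal D\Theta$.

\subsection{The representation $\V$}
In the rest of this section we assume \eqref{list}. Put $\Theta_\mu=\sum_{\lambda\in\mu+mQ}e_\lambda$ and $\pi=\prod_{\alpha\in\Phi_J^+}\alpha\in\C[\h]$. For $\beta\in Q/uQ$, $r,s\in\C$ and $b\in\h$, define
\[A_\beta(r,s,b)=\sum_{w\in\W}\epsilon(w)\,(w\pi)(rx+sy+b)\,\Theta_{w\xi+\kappa\beta}.\]
Here $(w\pi)(rx+sy+b)$ is the product of the commuting operators $rx_\alpha+sy_\alpha+(\alpha,b)$ over $\alpha\in w\Phi_J^+$. Since $F=1$, Proposition \ref{char} and Weyl's dimension formula show that the numerator of $L_k$ is a nonzero multiple of $A_0(1,0,0)$.

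Let $U_j$ be the space of homogeneous constant coefficient differential operators of order $j$ on $\h$, modulo those that kill every $w\pi$.

\begin{thm}\label{theta}
The functions $A_\beta(r,s,b)$ span $\V$, and
\begin{equation}\label{Vdec}
\V\simeq\C[Q/uQ]\otimes\bigoplus_{j=0}^dU_j\otimes\Sym^{d-j}\C^2.
\end{equation}
There is a fourth root of unity $\varepsilon$ such that
\begin{align*}
X_\nu A_\beta(r,s,b)&=e^{2\pi i\kappa(\beta,\nu)}A_\beta(r,s,b+\kappa s\nu),\\
Y_\nu A_\beta(r,s,b)&=A_{\beta+\nu}(r,s,b-\kappa r\nu),\\
wA_\beta(r,s,b)&=A_{w\beta}(r,s,wb),\\
T_0A_\beta(r,s,b)&=e^{\pi i\kappa|\beta|^2}A_\beta(r+s,s,b),\\
SA_\beta(r,s,b)&=\varepsilon u^{-\ell/2}\sum_{\beta'\in Q/uQ}e^{-2\pi i\kappa(\beta,\beta')}A_{\beta'}(-s,r,b).
\end{align*}
The non-logarithmic part $\V_0$ is spanned by the $A_\beta(1,0,b)$ and has dimension $u^\ell\sum_j\dim U_j$.
\end{thm}

\begin{proof}
The first four formulas follow directly from \eqref{conj}. For the last one, Poisson summation shows that $S\Theta_\mu$ is a constant multiple of $\sum e^{-2\pi i(\mu,\mu')/\kappa}\Theta_{\mu'}$, where $\mu'$ runs over $u^{-1}P/mQ$. Since $u$ is prime to $m|P/Q|$, we have
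\begin{equation}\label{crt}
u^{-1}P/mQ=P/mQ\oplus\kappa Q/mQ.
\end{equation}
So $SA_\beta(r,s,b)$ is a constant multiple of
\[\sum_{\beta'}e^{-2\pi i\kappa(\beta,\beta')}\sum_{\mu\in P/mQ}\pi_\mu(-sx+ry+b)\,\Theta_{\mu+\kappa\beta'},\quad
\pi_\mu=\sum_w\epsilon(w)e^{-2\pi i(w\xi,\mu)/\kappa}\,w\pi.\]
We have $\pi_{w\mu}=\epsilon(w)w\pi_\mu$. If $(\mu,\alpha)\in m\Z$, then $s_\alpha$ fixes $\mu$ modulo $mQ$, so $\alpha$ divides $\pi_\mu$. But $\pi_\mu$ is homogeneous of degree $d$. By Lemma \ref{unique}, it vanishes unless $\mu\in\W\xi+mQ$, and $\pi_\xi$ is a multiple of $\pi$. This proves the formula for $S$ up to a constant, which $S^4=1$ determines up to a fourth root of unity.

The span of the $A_\beta(r,s,b)$ is thus stable under all our operators, and it contains $\V$. Put $\chi_\beta(\nu,n)=e^{2\pi i\kappa((\beta,\nu)+n|\beta|^2/2)}$. Up to a nonzero constant,
\begin{equation}\label{cyclic}
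X_\nu T_0^nS\ch L_k=\sum_\beta\chi_\beta(\nu,n)\,A_\beta(n,1,\kappa\nu).
\end{equation}
The $\chi_\beta$ are distinct characters of $Q\oplus\Z$, and the other factors are polynomial in $(\nu,n)$. So the functions \eqref{cyclic} span a space containing every $A_\beta(r,1,b)$. By homogeneity it contains every $A_\beta(r,s,b)$.

Finally, expand $A_\beta(r,s,b)$ in powers of $b$. We obtain a surjection from the right side of \eqref{Vdec} to $\V$, given by
\[\beta\otimes\partial\otimes(r,s)^{d-j}\longmapsto\sum_w\epsilon(w)(\partial\,w\pi)(rx+sy)\,\Theta_{w\xi+\kappa\beta}.\]
By \eqref{crt}, the series $\Theta_{w\xi+\kappa\beta}$ are linearly independent for $w\in\W/W_J$ and $\beta\in Q/uQ$. By the PBW theorem, $p\otimes(r,s)^n\mapsto p(rx+sy)$ embeds $\bigoplus_n\C[\h]_n\otimes\Sym^n\C^2$ in $\mathcal D$. So the surjection is injective. The description of $\V_0$ follows.
\end{proof}

Let $\mathcal H_j$ be the space of homogeneous polynomials of degree $j$ on $\h$ killed by the Laplacian. In type $E$, the $\W$-module $\mathcal H_2$ is irreducible, and so is $\mathcal H_3$ for $E_8$. Here $\pi$ is a product of $d\le2$ orthogonal roots, so its translates span $\mathcal H_d$. In type $D_{2n}$, with the usual coordinates $z_i$, we have $\pi=\prod_{i=1}^{n-1}(z_{2i}-z_{2i+1})$. Its translates span the squarefree monomials of degree $d=n-1$. Thus, for $j\le d$,
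\begin{equation}\label{Uj}
\dim U_j=\dim\mathcal H_j\ \text{ in type }E,\qquad \dim U_j=\binom{2n}{j}\ \text{ in type }D_{2n}.
\end{equation}

\begin{lemma}\label{schur}
Every endomorphism of $\V$ that commutes with the double affine Weyl group is a scalar.
\end{lemma}

\begin{proof}
It commutes with the semisimple and unipotent parts of $X_\nu$ and $Y_\nu$. The semisimple parts act irreducibly on the first factor of \eqref{Vdec}. So it comes from an endomorphism $\psi$ of the second factor. This $\psi$ commutes with $\W$ and with the operators that send $A(r,s,b)$ to $(r_0s-s_0r)\partial_\nu A(r,s,b)$, where $\partial_\nu$ acts on $b$ and $(r_0,s_0)\in\C^2$.

An invariant differential operator without constant term kills $\pi$, because it preserves $W_J$-anti-invariance and lowers the degree. So $U_j^{\W}=0$ for $j>0$, and $\psi$ preserves $U_0\otimes\Sym^d\C^2$. This subspace generates the second factor under the operators above. For fixed $(r_0,s_0)\neq0$, their common kernel in it is the line through $(r_0,s_0)^d$. All these vectors are therefore eigenvectors of $\psi$, and $\psi$ is a scalar.
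\end{proof}

\section{Conformal blocks}\label{s:blocks}

\subsection{Two commutative algebras}
Let $v\in V^k$ have $\h$-weight zero. Its zero mode $o(v)$ acts on the highest weight vector of $M(\lambda)$ by a polynomial $p_v(\lambda)$. Let $\bar p_v$ be the restriction to $\h$ of the image of $v$ in the $C_2$-algebra $\C[\g]$ of $V^k$. If $v$ has conformal weight $n$, then $p_v$ has degree at most $n$ and its part of degree $n$ is $\bar p_v$. With $v$ running over the vectors of $\h$-weight zero in $N$, we have
\[\B=\C[\h]/(p_v),\qquad\R=\C[\h]/(\bar p_v).\]
By Zhu's theory \cite{Z}, $L(\lambda)$ is an $L_k$-module if and only if $\lambda\in\operatorname{Spec}\B$.

\subsection{One-point functions}
Suppose that $(\alpha,z)\notin\Z+\tau\Z$ for all roots $\alpha$, as is the case on $\Omega$. Let $\mathfrak g_{z,\tau}$ be the space of meromorphic maps $f:\C\to\g$ with poles in $\Z+\tau\Z$ such that
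\[f(t+1)=f(t),\qquad f(t+\tau)=e^{2\pi i\ad z}f(t).\]
They act on $V^k$ through their Laurent expansions at $t=0$. Let $\omega_\tau(t)$ be the logarithmic derivative of the odd Jacobi theta function.

A \emph{one-point function} is a linear map $\phi$ from $V^k$ to holomorphic functions on $\Omega$ such that
\begin{enumerate}
\item[(i)] $\phi(fv)(z,\tau)=0$ for $f\in\mathfrak g_{z,\tau}$;
\item[(ii)] $\phi((b\,\omega_\tau)v)=\partial_b\phi(v)$ for $b\in\h$;
\item[(iii)] $(4\pi i\kappa\,\partial_\tau-\Delta_z)(D\phi(\mathbf 1))=0$.
\end{enumerate}
Condition (iii) is Bernard's equation \cite{Be}.

Let $n\ge1$, and let $a$ be a root vector or an element of $\h$. Then $at^{-n}$ is the principal part of an element of $\mathfrak g_{z,\tau}$, unless $n=1$ and $a\in\h$, in which case it is the principal part of $a\omega_\tau$. By induction on the conformal weight,
\begin{equation}\label{rec}
D\phi(v)=\mathcal P_v\big(D\phi(\mathbf 1)\big)
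\end{equation}
for a differential operator $\mathcal P_v$ in $z$ that does not depend on $\phi$. Its coefficients are globally meromorphic, holomorphic on $\Omega$, and invariant under $X_\nu$ and $T$. We identify $\phi$ with $\phi(\mathbf1)$. The space $\CB$ of \emph{conformal blocks} consists of the one-point functions that vanish on $N$.

Let $\iota$ be Zhu's linear automorphism of $V^k$ attached to the coordinate change $t\mapsto e^{2\pi it}-1$. It preserves $N$. For a highest weight module $M$ of level $k$, the trace
\[\phi_M(v)=\Tr_M\,o(\iota v)\,e^{2\pi iz}q^{L_0-c/24}\]
is a one-point function. Indeed, (i) and (ii) are Zhu's recursion formulas with a Cartan insertion \cite{Z,BKT}, and (iii) holds for each $e_\lambda$. So $\CB$ contains the character of every highest weight $L_k$-module.

\begin{prop}\label{blocks}
We have $\V\subset\CB$ and $\dim\CB\le\dim\R$.
\end{prop}

\begin{proof}
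By \eqref{rec}, the one-point function of $L_k$ extends meromorphically to all $(z,\tau)$. We show that the transforms of such a function $\phi$ satisfy the same equations. For (iii) this is the invariance of the heat equation. For $X_\nu$, $T$ and $w$, conditions (i) and (ii) are immediate.

For $b\in\h$, the operator $g_b=\exp(2\pi i\,b(1))$ on $V^k$ preserves $N$ and satisfies
\[g_b\,f\,g_b^{-1}=e^{2\pi it\ad b}f+2\pi ik\Res_t(b,f).\]
The residue vanishes for $f\in\mathfrak g_{z,\tau}$, since $(b,f)$ is elliptic. Define
\begin{align*}
(Y_\nu\phi)(v)&=e^{2\pi ik(\nu,z)+\pi ik\tau|\nu|^2}\,\phi(g_\nu v)(z+\tau\nu,\tau),\\
(S\phi)(v)&=e^{-\pi ik|z|^2/\tau}\,\phi(\tau^{-L_0}g_{-z/\tau}\,v)(z/\tau,-1/\tau).
\end{align*}
Both vanish on $N$. Conjugation by $\tau^{-L_0}$ is the substitution $t\mapsto\tau t$. Hence $g_\nu$ conjugates $\mathfrak g_{z,\tau}$ to $\mathfrak g_{z+\tau\nu,\tau}$, and $\tau^{-L_0}g_{-z/\tau}$ conjugates it to $\mathfrak g_{z/\tau,-1/\tau}$. This gives (i). Since $\omega_\tau(\tau t)=\tau^{-1}\omega_{-1/\tau}(t)-2\pi it$, the same two operators conjugate $b\,\omega_\tau$ to
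\[b\,\omega_\tau+2\pi ik(\nu,b)\quad\text{and}\quad \tau^{-1}b\,\omega_{-1/\tau}-2\pi i\,b(1)-2\pi ik(z,b)/\tau.\]
These are the terms produced by applying $\partial_b$ to the two definitions, which gives (ii). So $\V\subset\CB$.

Now fix $(z,\tau)\in\Omega$, and suppose that $\phi(v)(z,\tau)=0$ for all $v$. By (ii), all $z$-derivatives of $\phi(\mathbf1)$ vanish at this point, and then $\phi=0$ by (iii). So $\CB$ embeds in the dual of $L_k/\mathfrak g_{z,\tau}L_k$. In this quotient, a vector $a(-n)v$ is congruent to a vector of smaller conformal weight if $n\ge2$, or if $n=1$ and $a$ is a root vector. The quotient is therefore spanned by lifts of a homogeneous basis of $\R$.
\end{proof}

\subsection{Leading terms}
Order the rational weights $\lambda$ by the value of $|e_\lambda|$ at a fixed generic point of $\Omega$. Every nonzero $f\in\V$ then has a \emph{leading term} $f_\lambda e_\lambda$ in the expansion of $Df$.

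\begin{prop}\label{leading}
The exponent $\lambda$ of a leading term lies in $\operatorname{Spec}\B$. Moreover $\dim\V\le\dim\B$.
\end{prop}

\begin{proof}
Apply \eqref{rec} to the traces on all Verma modules. For $v$ of $\h$-weight zero we find
\[\mathcal P_v=p_{\iota v}(x)+\sum_\eta e^{-\eta}\mathcal P_{v,\eta}.\]
Here $\eta$ runs over the nonzero sums of positive affine roots, and the $\mathcal P_{v,\eta}$ have constant coefficients. On $\Omega$ we have $|e^{-\eta}|<1$. If $v\in N$, then $\mathcal P_v(Df)=0$, and hence $p_{\iota v}(x)(f_\lambda e_\lambda)=0$.

The solutions of these equations of the form $p(z)e^{2\pi i(\lambda,z)}$, with $p$ a polynomial, form the dual of the local ring $\B_\lambda$. By the heat equation, $f_\lambda$ is determined by $f_\lambda(z,0)$. So the leading terms with exponent $\lambda$ span a space of dimension at most $\dim\B_\lambda$. Both claims follow.
\end{proof}

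\begin{thm}\label{fail}
Theorem D holds.
\end{thm}

\begin{proof}
If $(\g,m)$ is not in the table, then $L_k$ is not quasi-lisse, and it has infinitely many simple ordinary modules by \cite[\S1.5]{ADS}.

Otherwise $F\ne1$. Decompose the numerator in Proposition \ref{char} according to the elements $g\in F$. The operators $Y_{u\nu}$ translate the summation variable. They act unipotently on the term $g=1$. Since $G$ is adjoint, they have only nontrivial generalised eigencharacters on the other terms. These other terms do not cancel, because $e_\rho$ has coefficient $1$ in the numerator and $1/|F|$ in the term $g=1$.

So $\V$ contains a nonzero generalised eigenvector $f$ of the $Y_{u\nu}$ with nontrivial eigencharacter. Then $Sf$ is such a vector for the $X_{u\nu}$, and none of its exponents lies in $u^{-1}P$. By Proposition \ref{leading}, some $L(\lambda)$ with $\lambda\notin u^{-1}P$ is an $L_k$-module. The orbit of $\rho$ under the extended affine Weyl group is contained in $u^{-1}P$.
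\end{proof}

\section{Singular vectors and Cherednik algebras}\label{s:sing}

From now on we assume \eqref{list}.

\subsection{Singular vectors}
Consider the following highest weights $\mu$, degrees $d_\mu$, and irreducible $\W$-modules $\mathsf E_\mu\subset\C[\h]_{d_\mu}$. In type $D_{2n}$, the set $K\subset\{1,\dots,2n\}$ has $n$ elements and $z_K=\prod_{i\in K}z_i$.
\[
\begin{array}{c|cc|cccc}
&\multicolumn{2}{c|}{(D_{2n},2n)}&(E_6,9)&(E_7,14)&(E_8,24)&(E_8,20)\\\hline
\mu&2\varpi_1&2\varpi_{2n-1},\ 2\varpi_{2n}&\varpi_1+\varpi_6&\varpi_6&\varpi_1&\varpi_7\\
d_\mu&2&n&2&2&2&3\\
\mathsf E_\mu&\langle z_i^2-z_j^2\rangle&\langle z_K\pm z_{K^c}\rangle&\mathcal H_2&\mathcal H_2&\mathcal H_2&\mathcal H_3
\end{array}
\]
Each $\mathsf E_\mu$ occurs once in $\C[\h]_{d_\mu}$. The simple $\g$-module of highest weight $\mu$ is \emph{small}, meaning that twice a root is never a weight. Its zero weight space is $\mathsf E_\mu$, except in the last column, where it is $\mathcal H_3\oplus\Lambda^2\h$; see \cite{R2}.

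\begin{lemma}\label{sing}
For each such $\mu$, the ideal $N$ contains a simple $\g$-module $N_\mu$ of highest weight $\mu$ and conformal weight $ud_\mu$ that is killed by $t\g[t]$.
\end{lemma}

\begin{proof}
The Coxeter group $W_u$, the stabiliser $W_J$ and the orbit $W_u\xi$ do not depend on $u$. So Fiebig's theorem \cite{F} gives an equivalence between the vacuum blocks for different $u$. It preserves Verma modules and $V^k$; see \cite[\S3.3]{JSW}. Thus $\dim\Hom(M(\mu+\rho),V^k)$ does not depend on $u$, and we may take $u=1$.

The required vectors are given in \cite{Pe,AKMPP} for type $D$, and in \cite{AM} for $(E_6,9)$, $(E_7,14)$ and $(E_8,24)$. Consider $(E_8,20)$. The nonzero dominant weights with $(\mu,\mu+2\rho)\le120$ are $\varpi_8$, $\varpi_1$ and $\varpi_7$, with values $60$, $96$ and $120$. Only the last value is divisible by $2m$.

Let $\alpha$ be a positive root, and let $n_7$ be its coefficient of $\alpha_7$. Then $(\varpi_7+\rho,\alpha)\le32$. The value $20$ occurs only for $n_7=2$ and height $18$, and there are two such roots. By Lemma \ref{unique}, $\varpi_7+\rho\in W_u\xi$. Proposition \ref{char} now shows that the lowest graded piece of $N$ has conformal weight $3$ and is a nonzero sum of copies of the module of highest weight $\varpi_7$. This piece is killed by $t\g[t]$.
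\end{proof}

Let $\a$ and $\tilde\a$ be the ideals of $\C[\h]$ generated by the $\bar p_v$ and the $p_v$ respectively, where $v$ runs over the zero weight spaces $N_\mu^0$. Then
\begin{equation}\label{upper}
\dim\R\le\dim\C[\h]/\a,\qquad \dim\B\le\dim\C[\h]/\tilde\a\le\dim\C[\h]/\a.
\end{equation}

\subsection{The rational Cherednik algebra}
The rational Cherednik algebra with parameter $u/m$ acts on $\C[\h]$ through $\W$, multiplication operators, and the Dunkl operators
\[\partial_b-\frac um\sum_{\alpha>0}\frac{(\alpha,b)}{\alpha}(1-s_\alpha).\]
This is the standard module $\mathfrak M(\mathrm{triv})$. Its unique simple quotient is $\mathfrak L_{u/m}(\mathrm{triv})$.

\begin{prop}\label{rational}
The ideal $\a$ is a proper submodule of $\mathfrak M(\mathrm{triv})$, and $\dim\C[\h]/\a\le\dim\V$.
\end{prop}

\begin{proof}
For $v\in N_\mu^0$ and $b\in\h$, the identity of \cite[Lemma 2.1]{ADS} reads
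\[\kappa\,\partial_b\bar p_v=\sum_{\alpha>0}\frac{(\alpha,b)}{\alpha}\,\bar p_{f_\alpha e_\alpha v},\]
where $e_\alpha,f_\alpha$ are Chevalley root vectors. By smallness, $f_\alpha e_\alpha=1-s_\alpha$ on $N_\mu^0$. So the Dunkl operators kill $\bar p_v$, and $\a$ is a proper submodule.

At a noncritical level, a singular vector has nonzero image in $\C[\g]$ \cite{AJM}. Since $G\h$ is dense in $\g$, the $\W$-equivariant map $v\mapsto\bar p_v$ is nonzero on $N_\mu^0$. For $(E_8,20)$ it kills $\Lambda^2\h$, because $-1\in\W$ acts trivially there while the degree $3u$ is odd. In every case we obtain a nonzero homomorphism $\mathfrak M(\mathsf E_\mu)\to\mathfrak M(\mathrm{triv})$. The ideal $\a$ is the sum of the images.

Suppose first that $u=1$. By multiplicity one, each of these $\Hom$ spaces is a line, and $\a$ is generated by the subspaces $\mathsf E_\mu\subset\C[\h]$. In type $E$ we get $\a=(\mathcal H_{d+1})$. Since $\h\cdot\mathcal H_j=\mathcal H_{j+1}\oplus|z|^2\mathcal H_{j-1}$ for $j\ge1$, the quotient is spanned by the spaces $|z|^{2i}\mathcal H_j$ with $i+j\le d$. In type $D_{2n}$, the ideal is generated by the $z_i^2-z_j^2$ and the squarefree monomials of degree $n$. The quotient is spanned by the products of $|z|^{2i}$ with squarefree monomials of degree $j$, where $i+j\le d$. By \eqref{Uj}, in both cases
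\[\dim\C[\h]/\a\le\sum_{j=0}^d(d-j+1)\dim U_j.\]

Now let $u$ be arbitrary. Since $m\ne2$, \cite[Theorem 5.12]{Ro} gives an equivalence between the categories $\mathcal O$ with parameters $1/m$ and $u/m$. It preserves standard modules and their labels, except for possible exchanges among the representations of dimension $512$ of $E_7$ and $4096$ of $E_8$. The $\Hom$ spaces above are therefore still lines, and the equivalence matches the two modules $\C[\h]/\a$.

Expand their classes in standard modules. The dimensions of the labels agree, and the degrees of the generators relative to $\mathfrak M(\m athrm{triv})$ are multiplied by $u$. So the Hilbert series satisfy $H_u(t)=H_1(t^u)(1-t^u)^\ell/(1-t)^\ell$. The dimension is multiplied by $u^\ell$, and \eqref{Vdec} completes the proof.
\end{proof}

\subsection{The graded Cherednik algebra}
For $i\in I$, define an operator on $\C[\h]$ by
\[\sigma_if=s_if+\frac{f-s_if}{a_i}.\]
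It fixes the $s_i$-invariants and negates their products with $a_i-1$. Together with multiplication operators, the $\sigma_i$ define the polynomial representation of the graded Cherednik algebra of slope $u/m$, after a rescaling of the variables of \cite{OY}. For $i\in\bar I$, the computation below is the classical relation for Harish-Chandra projections; see \cite{KNV}.

\begin{lemma}\label{trig}
The ideal $\tilde\a$ is stable under $\sigma_i$ for all $i\in I$.
\end{lemma}

\begin{proof}
Since $\sigma_i(fp)=s_i(f)\sigma_i(p)+a_i^{-1}(f-s_if)p$, it is enough to show that the span of the $p_v$, $v\in N_\mu^0$, is stable.

As $N_\mu$ is killed by $t\g[t]$, its modes transform as the loop module $N_\mu[t^{\pm1}]$ under the affine Lie algebra. Let $e_i,f_i$ be Chevalley generators. By smallness, $N_\mu^0$ is spanned by vectors $v$ such that $o(v)$ has spin $0$ or $1$ for this $\mathfrak{sl}_2$. Take $\lambda$ with $a_i(\lambda)=n\in\Z_{>0}$, and let $v_\lambda$ be the highest weight vector of $M(\lambda)$. Then $f_i^nv_\lambda$ is singular, and $o(v)$ acts on it by $p_v(s_i\lambda)$.

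In spin $0$, the operator $o(v)$ commutes with $f_i$, so $p_v(s_i\lambda)=p_v(\lambda)$. In spin $1$, write $[o(v),f_i]v_\lambda=c'f_iv_\lambda$. Applying $e_i$ gives $(n-1)c'=-2p_v(\lambda)$. Since $(\ad f_i)^2o(v)=0$, we also have $p_v(s_i\lambda)=p_v(\lambda)+nc'$. Hence
\[(n-1)\,p_v(s_i\lambda)=-(n+1)\,p_v(\lambda).\]
These $\lambda$ are Zariski dense. So $p_v$ is $s_i$-invariant in spin $0$, and is $a_i-1$ times an invariant in spin $1$. In both cases $\sigma_ip_v=\pm p_v$.
\end{proof}

\section{The affine Springer fibre}

\subsection{Fixed points}
Recall that $\Fl_\gamma=\{g\mathbf I\mid\operatorname{Ad}_{g^{-1}}\gamma\in\operatorname{Lie}\mathbf I\}$. Since $\xi\in W_u\rho$, we may conjugate by a loop in $t^u$ and replace $\rho$ by $\xi$ in the definition of the $\C^\times$-action. Then $\gamma$ is generic in the sum $\mathfrak g_1$ of the root spaces whose affine roots take the value $1$ at $\xi$. It has the form $\gamma_1(t^u)$, where $\gamma_1$ is the corresponding element for $u=1$. Both $\gamma$ and $\gamma_1$ lie in the nilradical of the parahoric subalgebra attached to $J$. So their Springer fibres contain $C=P_J/B\simeq(\mathbb P^1)^d$.

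For $\lambda\in\hat Q=Q\oplus\Z\varpi_0$, let $\L_\lambda$ be the line bundle on $\Fl$ whose fibre at $w\mathbf I$ has weight $w\lambda$. The components of $\Fl^{\C^\times}$ are the flag varieties $G_Jw\mathbf I/\mathbf I$, for $w\in W_J\backslash W$. Define an algebra map
\begin{equation}\label{chern}
\C[\h]\longrightarrow H^*(\Fl_\gamma^{\C^\times})
\end{equation}
by sending $(\nu,\cdot)$ to $u^{-1}c_1^{\C^\times}(\L_\nu)$, with the equivariant parameter set to $1$. The part of the target coming from $G_Jw\mathbf I/\mathbf I$ is supported at the point $w^{-1}\xi\in\h$. Let $\a_\gamma$ be the kernel of \eqref{chern}.

\begin{prop}\label{fixed}
The map \eqref{chern} is surjective, and each $G_Jw\mathbf I/\mathbf I$ contains at most one component of $\Fl_\gamma^{\C^\times}$. The ideal $\a_\gamma$ is maximal among the proper ideals stable under all $\sigma_i$. Moreover
\[\dim\bV=\dim H^*(\Fl_\gamma^{\C^\times})=\dim\mathfrak L_{u/m}(\mathrm{triv}).\]
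\end{prop}

\begin{proof}
As a $G_J$-module, $\mathfrak g_1$ has one irreducible summand for each $i\in I\setminus J$. This summand is the tensor product of the standard representations of the copies of $SL_2$ adjacent to $i$. The set $J$ is the branch node if $d=1$, it is $\{4,6\}$ for $(E_8,20)$, and it is $\{2,4,\dots,2n-2\}$ for $D_{2n}$. So the summands are of the form $\C$, $\C^2$ or $\C^2\otimes\C^2$. The components of $\gamma$ in them are nonzero, and nondegenerate in the last case.

Inside $G_Jw\mathbf I/\mathbf I\simeq(\mathbb P^1)^J$, the fibre $\Fl_\gamma$ is defined by asking each component of $\gamma$ to lie in a subspace stable under the variable Borel subgroup. Each such condition is vacuous, or impossible, or fixes one coordinate, or identifies two coordinates by an isomorphism of projective lines. The identifications form a forest, since the affine Dynkin diagram is a tree. So the intersection is empty or a product of projective lines, and its cohomology is generated by first Chern classes. The points $w^{-1}\xi$ are distinct for distinct cosets. Hence \eqref{chern} is surjective.

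By localisation, its target is the equivariant cohomology of $\Fl_\gamma$ with the parameter set to $1$. By the main theorems of \cite[\S1.2]{OY}, the image of the cohomology of $\Fl$ in this space is an irreducible quotient of the polynomial representation of the graded Cherednik algebra. Its dimension is that of $\mathfrak L_{u/m}(\mathrm{triv})$. This gives the statement on $\a_\gamma$ and the second equality.

The element $\zeta$ acts as a loop rotation of order $u$. So $\Fl^\zeta$ is the disjoint union of the orbits of the group of loops in $t^u$. These are indexed by the cosets $W_ut_\beta$, $\beta\in Q/uQ$. Each is a copy of $\Fl$, and meets $\Fl_\gamma$ in a copy of $\Fl_{\gamma_1}$. By \cite{GKM}, $\Fl_{\gamma_1}$ is paved by affine space bundles over the components of its fixed locus. These components have only even cohomology, which gives the first equality.
\end{proof}

\subsection{From line bundles to characters}
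On the component of $\Fl^\zeta$ indexed by $\beta$, the element $\zeta$ acts on $\L_{\nu+n\varpi_0}$ by $\chi_\beta(\nu,n)$. Indeed, $e^\delta(\zeta)=e^{-2\pi i\kappa}$, and the coefficient of $\delta$ in $t_\beta(\nu+n\varpi_0)$ is $-(\beta,\nu)-n|\beta|^2/2$. The class $[\L_\lambda]\in\bV$ is $\chi_\beta(\lambda)e^{c_1(\L_\lambda)}$ on this component.

\begin{prop}\label{period}
The assignment $[\L_{\nu+n\varpi_0}]\mapsto X_\nu T_0^nS\ch L_k$ defines a surjection onto $\V$ from the span of the classes $[\L_\lambda]$ in $\bV$.
\end{prop}

\begin{proof}
Surjectivity was shown after \eqref{cyclic}. To see that the map is well defined, suppose that $\sum_\lambda f_\lambda[\L_\lambda]=0$, and write $\lambda=\nu+n\varpi_0$. Fix $\beta$ and identify the corresponding component with $\Fl$. Then $\L_\lambda$ restricts to $\L_{\lambda'}$, where $\lambda'=w_1\nu+n\beta_1+un\varpi_0$ for some $w_1\in\W$ and $\beta_1\in Q$ depending only on $\beta$. Hence
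\[\sum_\lambda f_\lambda\,\chi_\beta(\lambda)\,e^{c_1(\L_{\lambda'})}=0\quad\text{in }H^*(\Fl_{\gamma_1}).\]

The relations among first Chern classes in $H^*(\Fl_{\gamma_1})$ form a $W$-stable ideal. This follows from the affine Springer action, which fixes $1$ and acts on the weights of line bundles in the standard way \cite{OY}. We may therefore apply any $t_{\nu'}w\in W$ to the weights $\lambda'$, add any $b\in\h$ to them, and integrate over $C$.

The integral of $e^{c_1(\L_{\nu+n\varpi_0})}$ over $C$ is a nonzero constant times $\pi(\nu)$. So
\[\sum_\lambda f_\lambda\,\chi_\beta(\lambda)\,\pi\big(ww_1\nu+n(w\beta_1+u\nu')+b\big)=0.\]
This is polynomial in $\nu'\in Q$, so it holds for all $\nu'\in\h$. After a change of variables,
\[\sum_\lambda f_\lambda\,\chi_\beta(\lambda)\,(w\pi)(nx+y+\kappa\nu)=0\qquad(w\in\W)\]
as a polynomial in commuting variables $x,y\in\h$. Symmetrisation carries this identity to the same identity in $\mathcal D$, because the factors of each term commute there. By \eqref{cyclic}, we get $\sum f_\lambda X_\nu T_0^nS\ch L_k=0$.
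\end{proof}

\subsection{Proof of the main theorem}

\begin{thm}\label{main}
Theorems A, B and C hold.
\end{thm}

\begin{proof}
Propositions \ref{blocks}, \ref{leading}, \ref{fixed} and \ref{period}, together with \eqref{upper}, give
\begin{gather*}
\dim\V\le\dim\CB\le\dim\R\le\dim\C[\h]/\a,\\
\dim\V\le\dim\B\le\dim\C[\h]/\tilde\a\le\dim\C[\h]/\a,\\
\dim\V\le\dim\bV=\dim\mathfrak L_{u/m}(\mathrm{triv})\le\dim\C[\h]/\a.
\end{gather*}
The last step uses that $\a$ is a proper submodule. By Proposition \ref{rational}, $\dim\C[\h]/\a\le\dim\V$. So all these inequalities are equalities. In particular $\CB=\V$, the map of Proposition \ref{period} is an isomorphism $\bV\simeq\CB$, and
\[\B=\C[\h]/\tilde\a,\qquad\operatorname{gr}\B=\R=\mathfrak L_{u/m}(\mathrm{triv}).\]

\emph{Theorems A and C.} The weight $\xi$ is dominant for $W_u$. So it is the leading exponent of $A_0(1,0,b)$ whenever $\pi(b)\ne0$. By Proposition \ref{leading}, $\tilde\a$ vanishes at $\xi$. So does $\a_\gamma$, because $C\subset\Fl_\gamma$. Thus $\tilde\a+\a_\gamma$ is a proper ideal, and it is stable under the $\sigma_i$ by Lemma \ref{trig}. Proposition \ref{fixed} gives $\tilde\a\subset\a_\gamma$. These ideals have the same codimension, so they are equal and $\B\simeq H^*(\Fl_\gamma^{\C^\times})$. Taking spectra, and conjugating $\xi$ back to $\rho$, gives the bijection of Theorem A. Theorem C follows as well.

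\emph{Theorem B.} The vacuum character is fixed by $\W$ and by the $X_\nu$. So $S\ch L_k$ is fixed by $\W$ and by the $Y_\nu$. We have
\[Y_{-\beta}X_\nu Y_\beta=e^{2\pi i\kappa(\beta,\nu)}X_\nu,\qquad Y_{-\beta}T_0Y_\beta=e^{\pi i\kappa|\beta|^2}X_\beta T_0.\]
These are the formulas for the action of $t_\beta$ on $e^\nu$ and $e^{\varpi_0}$ when $e^\delta=e^{-2\pi i\kappa}$. It follows that $w[\L_\lambda]=[\L_{w\lambda}]$ defines an action of $W$ on $\bV$, in which $t_\beta$ corresponds to $Y_{-\beta}$. Multiplication by $[\L_\nu]$ corresponds to $X_\nu$, and multiplication by $[\L_{\varpi_0}]$ corresponds to $T_0$. So the isomorphism respects the double affine Weyl group.

The operators $S$ and $T$ induce the standard automorphisms of this group. By Lemma \ref{schur}, this property determines them up to scalars. This proves the existence and uniqueness of the projective action on $\bV$, and identifies it with the modular action.

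Finally, the character of a simple highest weight $L_k$-module lies in $\CB=\V$. It is an eigenvector of $T$ and of the $X_\nu$, so it lies in $\V_0$. These characters are linearly independent. Conversely, $\V_0$ has $\dim\V_0$ distinct leading exponents, and each is a point of $\operatorname{Spec}\B$ by Proposition \ref{leading}. So the simple characters form a basis of $\V_0$. By Theorem \ref{theta}, the modular transforms of $\V_0$ contain $A_\beta(r,s,b)$ for all coprime integers $r,s$. Hence they span $\CB$.
\end{proof}

The numbers in the introduction follow from Theorem \ref{theta} and \eqref{Uj}.

\end{document}
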